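\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\newtheorem*{restatemain}{Theorem~\ref{Thm:Main}}
\newtheorem*{restateloom}{Corollary~\ref{Cor:Loom}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bdy}{\partial}

\title{From fibrations to Anosov flows}
\author{Claude}
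\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed hyperbolic three-manifold has a finite cover carrying an Anosov flow. The flow may be taken to be the Reeb flow of a contact form.
\end{abstract}

\maketitle

\section{Introduction}

The classical Anosov flows in dimension three are the geodesic flows of hyperbolic surfaces and the suspensions of toral automorphisms. Neither kind lives on a hyperbolic three-manifold. Goodman~\cite{Goodman} found the first examples that do. On the other hand, infinitely many closed hyperbolic three-manifolds carry no Anosov flow~\cite{RSS}.

Much more is known if we allow singular orbits and finite covers. Suppose that $M$ is a closed hyperbolic three-manifold. By work of Agol and Wise~\cite{Agol08, Agol13, Wise}, some finite cover of $M$ fibres over the circle, and so carries a pseudo-Anosov suspension flow. Drilling out the singular orbits gives a veering triangulation~\cite{Agol11} and a loom space in the sense of Schleimer and Segerman~\cite{SS}. However, the singular orbits survive in every further cover. So does the Euler class of the fibration, while the Euler class of an Anosov flow is torsion.

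It has remained open whether $M$ always has a finite cover carrying a true Anosov flow; see Potrie's survey~\cite{Potrie}. We show that it does.

\begin{restatemain}
Every closed hyperbolic three-manifold has a finite cover carrying a contact Anosov flow.
\end{restatemain}

In the language of~\cite{SS}, this gives a loom space all of whose cusps come from regular orbits.

\begin{restateloom}
Every closed hyperbolic three-manifold has a finite cover containing a link whose complement has a veering triangulation with the following property. Its loom space is the universal cover of the strip $\{|x - y| < 1\}$, foliated horizontally and vertically, minus a discrete set.
\end{restateloom}

\subsection{This paper}

In Section~\ref{Sec:Curvature} we give a criterion for a manifold to be virtually Anosov. Roughly, the manifold should look locally like a fibration, and its Euler form should have a primitive which is very large across the local fibres. No true fibration satisfies this, by Stokes' theorem. So we will cut fibred covers of $M$ into pieces and reassemble them.

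Section~\ref{Sec:Planes} provides tools for altering a closed one-form on a sparse subset of a finite cover. In Section~\ref{Sec:Fibres} we use these, and a horseshoe, to find the surface along which we cut. Homologically it is a fibre, so the Euler form is exact on its complement. However, it is also malnormal, so its covers have a great deal of independent cohomology.

In Section~\ref{Sec:Reversal} we build a fibration which runs with the given one in part of a cover, and against it in another part. This lets the Euler classes of the two cancel. In Section~\ref{Sec:Tiles} we write the reassembly problem as a system of gluing equations, and solve it by linear programming duality. The proof gives no bound on the degree of the cover.

\subsection{Related work}

Earlier constructions of Anosov flows on hyperbolic manifolds, such as the surgeries of Goodman~\cite{Goodman}, Fried~\cite{Fried83}, and Foulon--Hasselblatt~\cite{FH}, produce the manifold along with the flow. They do not control its commensurability class. The closest result is due to B\'eguin, Bonatti, Ma, and Yu~\cite{BBMY}. They find Anosov flows on many hyperbolic mapping tori, whose monodromies realise a finite index subgroup of $\operatorname{Sp}_{2g}(\ZZ)$.

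We borrow several ideas. Proposition~\ref{Prop:Criterion} is a coarse version of the usual Jacobi field argument, and is close to Hozoori's criterion in terms of Reeb flows~\cite{Hozoori}. Quasi-Fuchsian surfaces transverse to suspension flows were studied by Cooper, Long, and Reid~\cite{CLR}. Homology products and their covers of prime power degree are central in work of Friedl and Vidussi~\cite{FV}. The use of Dehn filling to make subgroups independent is due to Wise~\cite{Wise}. Building a finite cover from a solution to gluing equations follows Agol~\cite{Agol13}.

\section{Curvature forms}
\label{Sec:Curvature}

All manifolds are oriented. A form or a class keeps its name when it is pulled back to a cover.

\begin{definition}
Suppose that $P$ is a three-manifold. A \emph{curvature form} on $P$ is a nowhere zero closed two-form $\Omega$, equipped with
\begin{itemize}
\item a vector field $R$ spanning $\ker \Omega$, so that $R$ and $\Omega$ give the orientation of $P$,
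\item a metric on the plane bundle $TP/R$ with area form $\Omega$, and
\item a metric connection on $TP/R$ with Euler form $-\Omega$.
\end{itemize}
\end{definition}

Note that $-\Omega$ is again a curvature form, with vector field $-R$.

Suppose that $(\alpha_1, \alpha_2)$ is a local oriented orthonormal coframe for $TP/R$, with connection form $\vartheta$. Then $\Omega = \alpha_1 \wedge \alpha_2$ and
\begin{equation}
\label{Eqn:Structure}
d\vartheta = 2\pi \Omega, \qquad
d\alpha_1 = \vartheta \wedge \alpha_2 + T_1, \qquad
d\alpha_2 = -\vartheta \wedge \alpha_1 + T_2,
\end{equation}
where the two-forms $T_i$ are the components of a tensor. The \emph{torsion} of $\Omega$ is the supremum of $|T_i(R, w)|$, over all coframes and all vectors $w$ of unit length in $TP/R$.

Suppose that $B$ is a primitive of $\Omega$. Subtracting $2\pi B$ from the connection makes it flat. We call $B$ \emph{rational} if this flat connection has finite holonomy. On a compact manifold, any primitive can be made rational by adding an arbitrarily small closed form. Two rational primitives differ by a closed form with rational periods.

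\begin{example}
\label{Exa:Fibration}
Suppose that $M$ is a closed hyperbolic three-manifold, and that $\omega$ is the closed one-form defining a fibration of $M$ over the circle. Choose a smooth family of hyperbolic metrics on the fibres. Extend their Levi-Civita connections to a metric connection on $\ker \omega$. Minus its Euler form is positive on the fibres. After rescaling the bundle metric it is a curvature form $\Omega_0$. We normalise its vector field $R_0$ so that $\omega(R_0) = 1$. We call $e = -[\Omega_0]$ the \emph{Euler class} of $\omega$.
\end{example}

\begin{proposition}
\label{Prop:Criterion}
Suppose that $P$ is a closed hyperbolic three-manifold with a curvature form $\Omega$. Suppose that $\Omega$ has a primitive $B$ so that $2\pi B(R)$ is everywhere greater than the torsion of $\Omega$. Then a finite cover of $P$ carries a contact Anosov flow, whose orbit space is the diagonal strip.
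\end{proposition}

\begin{proof}
We may assume that $B$ is rational. So a finite cover has a global coframe with $\vartheta = 2\pi B$. Let $(V_1, V_2, V_3)$ be the frame dual to $(\alpha_1, \alpha_2, \vartheta)$. Thus $V_3 = R/\vartheta(R)$. From~\eqref{Eqn:Structure} we have
\[
\mathcal{L}_{V_1} \vartheta = 2\pi \alpha_2, \qquad
\mathcal{L}_{V_1} \alpha_2 = p\,\vartheta + q\,\alpha_2,
\]
where $p = 1 + T_2(V_1, V_3)$ and $q = T_2(V_1, V_2)$. By hypothesis $p$ is positive.

Transport a vector $w$ by the flow of $V_1$. Set $x = \vartheta(w)$ and $m = \alpha_2(w)/x$. Then
\[
\dot{x} = 2\pi m x, \qquad \dot{m} = p + qm - 2\pi m^2.
\]
So, for small $c > 0$, the cone field $\{c \leq m \leq 1/c\}$ in the normal bundle of $V_1$ is strictly forward invariant, and its vectors grow exponentially. The cone field $\{c \leq -m \leq 1/c\}$ behaves in the same way in backward time. Thus $V_1$ is Anosov.

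Rotating the coframe through a constant angle does not change $\vartheta$. This gives a path of Anosov vector fields from $V_1$ to $-V_1$. By structural stability, every closed orbit of $V_1$ is freely homotopic to the reverse of a closed orbit. So every closed orbit is a corner of a lozenge~\cite{Fenley95}. On a hyperbolic manifold this happens only for skew $\RR$--covered flows~\cite{BFM}; that is, the orbit space is the diagonal strip. By Marty's theorem~\cite{Marty}, such a flow is orbit equivalent to a contact Anosov flow.
\end{proof}

\section{Planes and blocks}
\label{Sec:Planes}

\subsection{Subgroups}

From now on $M = \HH^3/\Gamma$ is a closed hyperbolic three-manifold. We freely replace $M$ by a finite cover. We identify $H_2(M)$ with $H^1(M)$. We call a subgroup of $\Gamma$ \emph{small} if it is non-trivial, quasi-convex, and of infinite index. For $H < \Gamma$ we set $M_H = \HH^3/H$.

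We use the following facts~\cite{Agol13, HW, Wise}; see~\cite{AFW} for a survey.
\begin{itemize}
\item We may assume that $M$ fibres, and that $\Gamma$ lies in the commutator subgroup of a right-angled Coxeter group.
\item A finitely generated subgroup of $\Gamma$ is quasi-convex unless it is a virtual fibre.
\item Quasi-convex subgroups are separable and are virtual retracts. Their double cosets are separable~\cite{Minasyan}.
\end{itemize}
These and the Klein combination theorem give the following.

\begin{lemma}
\label{Lem:Place}
Suppose that $H_1, \ldots, H_n$ are small. Suppose that $C_i \subset M_{H_i}$ is compact. Then, after conjugating $H_2, \ldots, H_n$, the groups generate their free product. Furthermore there is a finite cover of $M$, whose group retracts to this free product, in which the $C_i$ embed disjointly. \qed
\end{lemma}

\subsection{Scattered planes}

For the rest of this section we fix a smooth vector field $R$ and a rational closed one-form $\omega$ on $M$, with $\omega(R) = 1$. Let $h$ be a primitive of $\omega$ on $\HH^3$.

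A \emph{plane} is a co-oriented, properly embedded plane $X \subset \HH^3$ on which a quasi-Fuchsian subgroup of $\Gamma$ acts cocompactly. Choose a smooth function $\chi_X \colon \HH^3 \to [0,1]$, invariant under this subgroup. We require that, outside of a bounded neighbourhood of $X$, it is zero on the negative side and one on the positive side. We call $d\chi_X$ a \emph{step form} for $X$. Averaging $\chi_X$ along the flow for time $t$ gives a new step form with $|d\chi_X(R)| \leq 1/t$.

\begin{definition}
Suppose that $H$ is small. An $H$--invariant family $\calX$ of planes is \emph{scattered} if it is finite modulo $H$ and its planes have pairwise disjoint limit sets.
\end{definition}

Let $C$ be the convex hull of the limit set of $H$. The planes of $\calX$ are uniformly quasi-convex and uniformly close to $C$. So, if two of them come close to each other, then they do so near $C$. Thus for any $r$ there are, modulo $H$, only finitely many pairs within distance $r$. For each pair the $r$--neighbourhoods have bounded intersection.

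We always equip $\calX$ with $H$--invariant rational weights $c_X$. We choose the step forms equivariantly, and so that $|c_X \, d\chi_X(R)| \leq 1/4$. Set
\[
\xi_\calX = \sum_{X \in \calX} c_X \, d\chi_X.
\]
This descends to a closed form on $M_H$. Outside of a compact subset of $M_H$ the summands have disjoint supports. So there we have $|\xi_\calX(R)| \leq 1/4$.

The following is a version of the ping-pong lemma; compare~\cite{Gitik}.

\begin{lemma}
\label{Lem:Close}
Suppose that $\calX$ is scattered for $H$. Suppose that $r > 0$. Then there is a quasi-convex subgroup $J$, an amalgam of $H$ with finite index subgroups of the stabilisers of planes, with the following property. Any two distinct $J$--translates of members of $\{C\} \cup \calX$ which are within distance $r$ form a translate of a pair in $\{C\} \cup \calX$.
\end{lemma}

\begin{proof}
Let $X_i$ represent the $H$--orbits in $\calX$. Let $Q_i$ be the stabiliser of $X_i$. The nearest point projection of $C$ to $X_i$ lies within bounded distance of an orbit of $Q_i \cap H$. Fix a large $L$. By separability, $Q_i$ has a finite index subgroup $Q_i'$ containing $Q_i \cap H$ whose other elements move this projection at least $L$ away from itself. Let $J$ be generated by $H$ and the $Q_i'$.

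A reduced path in the Bass--Serre tree of the abstract amalgam gives a chain, alternating between translates of $C$ and planes. Suppose that $X$ is a plane in the interior of the chain. Its two neighbours have projections to $X$ at least $L$ apart. Also, consecutive planes have uniformly bounded projections to each other. By induction along the chain, when $L$ is large, all members before $X$ project uniformly close to the projection of its predecessor. Likewise, all members after $X$ project close to the projection of its successor. So members on opposite sides of $X$ in the chain are at least $L - O(1)$ apart, and the chain is followed by a uniform quasi-geodesic. The lemma follows.
\end{proof}

Summing over $J \cdot \calX$ gives a \emph{compactly supported} closed form $\xi_{J\calX}$ on $M_J$. For $r$ large, any given compact subset of $M_H$ embeds in $M_J$, and there $\xi_{J\calX} = \xi_\calX$. Also, any two summands with overlapping supports form a translate of such a pair from $\calX$.

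\subsection{Blocks}

Suppose that $H$ is small. Precompose $h$ with the nearest point projection to $C$, and smooth the result equivariantly. This gives a function $h_H$ so that $f = h - h_H$ descends to $M_H$, and so that $|dh_H|$ tends to zero at infinity in $M_H$. Fix a compact connected set $C_0 \subset M_H$, containing a compact core, outside of which $|dh_H(R)| \leq 1/4$. We are free to enlarge $C_0$.

\begin{lemma}
\label{Lem:Block}
There are $n > 0$ and a compact core $G$ of $M_H$, containing $C_0$ in its interior, with the following properties.
\begin{itemize}
\item The boundary of $G$ consists of surfaces $\bdy_\pm G \subset f^{-1}(\pm n)$, transverse to $R$, and of \emph{vertical annuli} foliated by flow segments from $\bdy_- G$ to $\bdy_+ G$.
\item The complement of the interior of $G$ is a product $\bdy G \times [0, \infty)$.
\item Every orbit with compact closure in $M_H$ lies in $G$.
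\end{itemize}
\end{lemma}

\begin{proof}
Take $n$ greater than the maximum of $|f|$ on $C_0$. The points of $f^{-1}(n)$ whose backward orbits meet $C_0$ form a compact set. Let $\bdy_+ G$ be a compact subsurface of $f^{-1}(n)$ containing this set in its interior. Let $S$ be the closure of its complement. Flowing $S$ back to $f^{-1}(-n)$ sweeps out a product $S \times I$. Let $G$ be the closure of the rest of $\{|f| \leq n\}$. Since $df(R) \geq 3/4$ off of $C_0$, the manifold $G$ is compact. Any component missing $C_0$ is a product, and we discard it.

The flow retracts $M_H$ to $G \cup (S \times I)$. Since $G$ is connected and contains a compact core, $H_1(S, \bdy S) = H_1(M_H, G) = 0$. So the components of $S$ are disks and half-open annuli. We add the disks to $\bdy_+ G$. The conclusions follow.
\end{proof}

We call the sutured manifold $G$ a \emph{block} for $H$.

\begin{remark}
\label{Rem:Flatten}
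There is a function $f_0$ on $G$, equal to $f$ near $\bdy G$, so that $df_0(R) \geq 0$, with strict inequality wherever $f_0 \neq 0$. To build it, take a function that rises from $-n$ to zero in a thin collar of $\bdy_- G$, rises from zero to $n$ in a thin collar of $\bdy_+ G$, and vanishes elsewhere. Near the vertical annuli blend it with $f$, using a cutoff which is constant on flow segments. This construction only uses the vector field near $\bdy G$.
\end{remark}

\begin{lemma}
\label{Lem:Extend}
Suppose that $H'$ has finite index in $H$. Let $G' \subset M_{H'}$ be the preimage of a block $G$. Suppose that $\calX$ is scattered for $H'$, and that $\xi_\calX$ is cohomologous to $\omega$ on $M_{H'}$. Then there is a compactly supported function $g$ on $M_{H'}$ with the following property. Let $J$ be given by Lemma~\ref{Lem:Close}, for large $r$. Set $\xi = \xi_{J\calX} + dg$ on $M_J$. Then $\omega - \xi$ equals $df$ near $G'$, and is positive on $R$ outside of the interior of $G'$.
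\end{lemma}

\begin{proof}
Let $h'$ be a primitive of $\xi_\calX$ on $\HH^3$. Then $h_H - h'$ is $H'$--invariant, so it is bounded on $C$. Consider the geodesic from any point to its projection $p \in C$. If a plane of $\calX$ comes close to this geodesic then it comes close to $p$. There are only boundedly many such planes. Thus $h_H - h'$ is bounded everywhere.

Set $g = \kappa \cdot (h_H - h')$, where $\kappa$ is a cutoff function on $M_{H'}$. We take $\kappa$ to be one near $G'$ and wherever two summands of $\xi_\calX$ overlap. We also take it to decay so slowly that $|(h_H - h') \, d\kappa(R)| \leq 1/4$. Then $\xi = dh_H$ near $G'$, and $|\xi(R)| \leq 1/2$ outside of the interior of $G'$.
\end{proof}

\section{Homology fibres}
\label{Sec:Fibres}

\begin{definition}
Suppose that $U \subset M$ is a connected, co-oriented, non-separating, incompressible surface. Let $N$ be the result of cutting $M$ along $U$. We call $U$ a \emph{homology fibre} if both inclusions of $U$ into $N$ induce isomorphisms on integral homology. We call $U$ \emph{malnormal} if the stabilisers of distinct lifts of $U$ to $\HH^3$ intersect trivially.
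\end{definition}

If $U$ is malnormal then it is quasi-Fuchsian, its lifts have pairwise disjoint limit sets, and $N$ is acylindrical.

\begin{proposition}
\label{Prop:Horseshoe}
Suppose that $\nu \in H^1(M; \QQ)$ is a fibred class. Then some finite cover $M'$ contains a malnormal homology fibre $U$, positively transverse to the pseudo-Anosov suspension flow of $\nu$. We may also arrange either one of the following.
\begin{enumerate}
\item Suppose that $e \in H^2(M; \QQ)$ vanishes on $\nu$, but not on some immersed quasi-Fuchsian surface. Then $e(U) = 0$.
\item Suppose that $H$ is small. Then $H' = H \cap \pi_1(M')$ is normal in $H$, its index is a power of two, and on $H'$ the class $\nu$ is a rational multiple of $[U]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By~\cite{GK} we may take the suspension flow to be generated by a smooth vector field $R$. We represent $\nu$ by a form with $\nu(R) = 1$, and apply Section~\ref{Sec:Planes} to this pair. The orbit space of the lifted flow is the universal cover of the fibre. A non-trivial element of $\Gamma$ fixes at most one of its points. The lifted orbits are uniform quasi-geodesics, and no two of them stay a bounded distance apart.

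\emph{The horseshoe.} Pick two periodic points in the interior of a non-singular rectangle of the orbit space. Let $a$ and $b$ be elements of $\Gamma$ which translate the corresponding orbits forward and preserve their half-leaves. For large even $m$, the actions of $a^m$ and $b^m$ on the rectangle give the two branches of a horseshoe. Both branches preserve the orientations of the foliations.

By~\cite{KM} there are planes $X_a$ and $X_b$ whose limit sets strictly separate the fixed points of $a$ and of $b$, respectively. For large $m$, the four planes $a^{\pm m/2} X_a$ and $b^{\pm m/2} X_b$ cut off half-spaces with disjoint closures at infinity. So $H_0 = \langle a^m, b^m \rangle$ is a Schottky group, and the $H_0$--translates of these planes form a scattered family $\calX$. We give its two orbits the weights $\nu(a^m)$ and $\nu(b^m)$. Thus $\xi_\calX$ represents $\nu$ on $H_0$.

An orbit with compact closure in $M_{H_0}$ follows the path spelled by a reduced bi-infinite word in $a^{\pm m}$ and $b^{\pm m}$, with an error independent of $m$. A primitive of $\nu$ increases along the orbit. So, for large $m$, only positive letters appear. Every positive word is followed by an orbit of the horseshoe. We deduce that the orbits contained in a block $G_0$ for $H_0$ are exactly those of the horseshoe.

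\emph{The surface.} Lemma~\ref{Lem:Extend} gives a group $J$ and a compactly supported form $\xi$ on $M_J$. Here $J$ is a free product, so it is small. By Lemma~\ref{Lem:Place} we may embed $G_0$ and the support of $\xi$ in a finite cover $M''$. There we set $u = \nu - \xi$.

To arrange (1), we also embed, disjointly, a neighbourhood of the given quasi-Fuchsian surface. We add to $u$ the multiple of its step form which makes $e(u) = 0$. This multiple does not depend on $M''$. So we may choose the step form beforehand, to ensure that $u(R)$ remains positive. To arrange (2), we instead embed a compact core of $M_H$ disjointly from the support of $\xi$. Then $u$ and $\nu$ agree on $H$.

On $G_0$ we replace $u = df$ by $df_0$, as in Remark~\ref{Rem:Flatten}. Now $u$ defines a map to the circle. Take the preimage of a finite, sufficiently dense, set which avoids the image of $f_0^{-1}(0)$. This is a closed surface, positively transverse to $R$, which meets every orbit except those of the horseshoe. So its complement, together with the exit boundary, is an index pair for the suspended horseshoe~\cite{Conley}. The homology of such a pair is the kernel and cokernel of multiplication by $1 - 2$ on $\ZZ$~\cite{BF}. Thus it vanishes. So every complementary component is a homology product, and the components of the surface are arranged in a cycle. Let $U$ be one of them. It is incompressible, since it is transverse to a pseudo-Anosov flow. Thus $U$ is a homology fibre and $u$ is a positive multiple of $[U]$. A closed orbit misses $U$ exactly when it lies in the horseshoe. In particular $[U]$ lies on the boundary of a fibred cone~\cite{Fried82}, so $U$ is quasi-Fuchsian.

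\emph{Malnormality.} Suppose that $\gamma \neq 1$ stabilises distinct lifts $\lambda$ and $\mu$ of $U$. We claim that their co-orientations agree; that is, their positive sides are nested. If not, then no orbit meets both. So their \emph{shadows} in the orbit space are disjoint. The frontier of a shadow consists of lines contained in stable or unstable leaves, and the shadow contains a one-sided neighbourhood of each such line~\cite{CLR, Fenley99}. Let $\ell$ be the frontier line of the shadow of $\lambda$ which faces the shadow of $\mu$. Define $\ell'$ symmetrically. Both lines are preserved by $\gamma$. So both lie in leaves through the fixed point $p$ of $\gamma$. Since $u(\gamma) = 0$, the point $p$ belongs to the horseshoe, and so is regular. The lines do not cross, so $\ell = \ell'$. Thus, in the other leaf through $p$, all points near $p$ (except $p$) give orbits meeting $U$. But the horseshoe accumulates at $p$ in this leaf. This contradiction proves the claim.

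Quasi-convex subgroups have finite height~\cite{GMRS}. So $\gamma$ fixes only a boundedly long path in the tree dual to $U$. By the claim this path is coherently oriented. Let $M'$ be the cyclic cover of $M''$, dual to $U$, whose degree is a power of two exceeding the bound. A single lift of $U$ to $M'$ is the desired surface.
\end{proof}

\begin{corollary}
\label{Cor:Setup}
After passing to a finite cover, $M$ has a fibration with Euler class $e$, and a malnormal homology fibre $U$, so that $e(U) = 0$.
\end{corollary}

\begin{proof}
Start with any fibred class $\nu_0$. Proposition~\ref{Prop:Horseshoe} gives a quasi-Fuchsian surface, of genus $g$ say, transverse to its flow. By Lemma~\ref{Lem:Place} there is a finite cover containing two disjoint copies, $Z_1$ and $Z_2$, and retracting to their wedge. Suppose that a connected surface maps to $Z_1 \vee Z_2$. If it has non-zero degree over one factor then its genus is at least $g$. If it has non-zero degree over both then, by considering cup products, its genus is at least $2g$. So $[Z_1] - [Z_2]$ has Thurston norm $4g - 4$, which is the sum of the norms of the $[Z_i]$.

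By~\cite[Theorem~5.1]{Agol08}, in a further cover $[Z_1] - [Z_2]$ lies in the closure of a fibred cone. Let $e$ be the Euler class of this cone. Since the norm is multiplicative under covers, we have $e(Z_1) < 0 < e(Z_2)$. Adding a non-negative multiple of either $[Z_i]$ to $\nu_0$ gives a fibred class~\cite{Fried82}. So there is a rational fibred class $\nu$ with $e(\nu) = 0$. We now apply Proposition~\ref{Prop:Horseshoe}(1).
\end{proof}

For the rest of the paper we fix $M$, $e$, and $U$ as in Corollary~\ref{Cor:Setup}. Let $\omega$, $\Omega_0$, and $R_0$ be as in Example~\ref{Exa:Fibration}, for the fibration with Euler class $e$. Let $N$ be $M$ cut along $U$. Let $M_\infty$ be the infinite cyclic cover dual to $U$. Then $H_2(M_\infty)$ is generated by $[U]$, so $\Omega_0$ is exact on $M_\infty$. An \emph{edge} of a cover of $M$ is a component of the preimage of $U$.

\section{Reversal}
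\label{Sec:Reversal}

\subsection{The reversed block}

Set $D = |\chi(U)|$. Let $W \subset M_\infty$ be the union of $D$ consecutive copies of $N$. Set $H = \pi_1(W)$. This is small, and $W$ lifts to a compact core of $M_H$. Let $G$ be a block for $H$, with respect to $\omega$ and $R_0$, containing $W$ in its interior. Thus $G$ is $W$ together with a collar. It has two boundary components, $\Sigma_0$ and $\Sigma_1$, each homeomorphic to $U$.

\begin{definition}
The \emph{reversed block} $G^*$ is the sutured manifold obtained from $G$ by exchanging $\bdy_+ G$ and $\bdy_- G$ inside of $\Sigma_0$. Its \emph{boundary field} is $-R_0$ near $\Sigma_0$ and $R_0$ near $\Sigma_1$.
\end{definition}

\begin{lemma}
\label{Lem:Taut}
The reversed block is taut.
\end{lemma}

\begin{proof}
Add to $\omega$ the differential of a function which is non-decreasing along the flow and tends to $\pm\infty$ at $\bdy_\pm G$. The kernel of the result is a taut foliation of the unreversed block $G$, transverse to $R_0$. So $G$ is taut, and its sutures are essential. Let $e_G$ be the Euler class of this foliation, relative to the vertical annuli. By Thurston's inequality~\cite{Thurston}, an incompressible surface $S$ bounded by sutures has $|e_G(S)| \leq -\chi(S)$. Set $S_i = \bdy_+ G \cap \Sigma_i$. Since $e(\Sigma_i) = 0$ we have
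\[
e_G(S_i) = \chi(S_i) = \chi(\Sigma_i - S_i) = -D/2.
\]

Suppose that $G^*$ is not taut. Then there is an incompressible surface $S$, with the same boundary and relative homology class as $\bdy_+ G^*$, so that $-\chi(S) < D$. Isotope $S$ to meet the $D + 1$ copies of $U$ in $W$ minimally. Suppose that it meets all of them. Since $N$ is acylindrical, each copy of $N$ then contains a part of $S$ with negative Euler characteristic. This is impossible.

So $S$ misses some copy of $U$, which divides it into surfaces $S'_0$ and $S'_1$. Up to orientation, $S'_i$ has the same boundary as $S_i$. So they differ by a multiple of $[U]$. Thus $|e_G(S'_i)| = D/2$ for both $i$. Therefore $-\chi(S) \geq D$, a contradiction.
\end{proof}

We call a class $y \in H^1(G^*; \RR)$ \emph{foliated} if it is represented by a closed form which is positive on some extension of the boundary field. This is an open condition. We use the same term in covers. We need Agol's fibring theorem in the following form.

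\begin{theorem}[Agol]
\label{Thm:Agol}
Suppose that the fundamental group of a taut sutured manifold lies in the commutator subgroup of a right-angled Coxeter group. Suppose that $y$ is a rational class in its first cohomology. Then there is a regular cover, of degree a power of two, in which $y$ is a limit of foliated classes.
\end{theorem}

This is~\cite[Theorem~6.1]{Agol08}, with two features of its proof made explicit; see also~\cite{FK}. First, the RFRS tower of~\cite[Theorem~2.2]{Agol08} is built by repeated doubling. So its normal cores have index a power of two, and the proof only uses covers from the tower. Second, the proof doubles the manifold along $\bdy_\pm$, and applies the induction of~\cite[Theorem~5.1]{Agol08} to the class of the doubling surface. Each step of that induction passes up the tower or perturbs the class arbitrarily slightly. We take the first perturbation to be in the direction of $y$, pulled back by the folding map.

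\begin{corollary}
\label{Cor:Both}
Suppose that $H'$ is normal in $H$, with index a power of two. Then $H'$ contains another such subgroup $H''$, and there is a class $y \in H^1(H''; \QQ)$, so that both $y$ and $-y$ are foliated in the corresponding cover of $G^*$.
\end{corollary}

\begin{proof}
Theorem~\ref{Thm:Agol} gives a rational foliated class $y_0$ in some cover. It then gives a foliated class $y$, in a further cover, as close as we like to $-y_0$. By openness $-y$ is also foliated. Finally, we intersect with $H'$ and take the normal core.
\end{proof}

A product in mod two homology remains so in any regular cover of degree a power of two. Thus all of these covers of $G$ are rational homology products. This is the reason for tracking the degree.

\subsection{A fibration with both signs}

\begin{proposition}
\label{Prop:Reversal}
There is a finite cover $M_1$ of $M$, with a curvature form $\Omega_1$, a rational closed one-form $b$ positive on the vector field of $\Omega_1$, and a set of edges, called \emph{cuts}, with the following properties.
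\begin{enumerate}
\item Near each cut we have $\Omega_1 = \pm\Omega_0$, as curvature forms. We call this sign the \emph{sign} of the cut.
\item The form $\Omega_1$ is exact on each component of the complement of the cuts.
\item For each cut, with sign $\pm$, some finite cover of $M_1$ has a rational closed form $b'$ so that $b'(R_0) > 0$ everywhere, and $b' = \pm b$ near a lift of the cut.
\item Some complementary component $Y_0$ lifts to $M_\infty$. Its positive cuts, with their boundary orientations, have non-zero sum in $H_2(M_\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Isolating the block.} Apply Proposition~\ref{Prop:Horseshoe}(2) to $\omega$ and $H$. We obtain a finite cover $M'$, a malnormal surface in it, and a subgroup $H'$. Let $G' \subset M_{H'}$ be the preimage of $G$. Let $\calX$ consist of those lifts of the malnormal surface which meet the preimage of $G'$ in $\HH^3$. This family is scattered. With a suitable constant weight it represents $\omega$ on $H'$. Let $g$ be the function given by Lemma~\ref{Lem:Extend}.

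Fix a thin collar of $U$. Choose a large compact connected set $C_1 \subset M_{H'}$. We call the edges of $M_{H'}$ which meet $C_1$ \emph{near}. We take $C_1$ so large that any lift to $\HH^3$ of any other edge has the following properties.
\begin{itemize}
\item Its collar misses the preimages of $G'$ and of the support of $g$.
\item If two step forms from $\calX$ have overlapping supports, then its collar meets at most one of these supports.
\end{itemize}
The second is possible because the two supports diverge outside of a bounded set, while the lifts of $U$ are uniformly quasi-convex.

The graph dual to the edges of $M_{H'}$ is a tree, because a single edge carries all of the rational homology. The near edges form a finite subtree. We replace $M'$ by a finite cover whose group contains $H'$ and retracts to it. By double coset separability, we may assume that the finite subtree embeds in the dual graph of $M'$. We now apply Lemmas~\ref{Lem:Close} and~\ref{Lem:Extend} inside of $\pi_1(M')$, and then use the separability of $J$. This gives a finite cover in which $C_1$ and the support of $\xi$ embed. There the closed form $x = \omega - \xi$ equals $df$ near $G'$, and is positive on $R_0$ outside of the interior of $G'$. The cuts are the edges which are not images of near edges. In further covers, the cuts are their preimages.

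Let $H''$ and $y$ be as in Corollary~\ref{Cor:Both}. Using the retraction, pass to the cover $M''$ induced by $H''$. Here the preimage $G''$ of $G'$ is connected, and $\pi_1(M'')$ retracts to $\pi_1(G'')$. So $y$ is the restriction of a rational closed form $\eta$ on $M''$.

Take two copies of the exterior of $G''$ and two copies of $G''$. Glue the first copy of $G''$ to the first exterior along $\Sigma_1$, and to the second along $\Sigma_0$. Glue the other copy in the opposite way. This gives a double cover $M_1$ of $M''$. (If it is disconnected, we keep the component containing the first copy of $G''$.) Equip the first exterior with $(\Omega_0, x)$ and the second with $(-\Omega_0, -x)$. Then the first copy of $G''$ has the boundary field of the reversed block, and the second has its negative. Since $y$ and $-y$ are both foliated, $y$ is foliated in both copies.

\emph{Filling in the blocks.} Fix one copy of $G''$. Add an exact form to $\eta$ to make it positive on an extension of the boundary field. As in the proof of Lemma~\ref{Lem:Taut}, choose a function $k$, tending to $\pm\infty$ at $\bdy_\pm G''$, so that $\eta + dk$ defines a foliation $\calD$. This has $\bdy_\pm G''$ as leaves, and is transverse to the boundary field. Its other leaves are the fibres of a fibration over the circle. These are non-compact, so they have infinite area.

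Near the boundary we identify $T\calD$ with the normal bundle of $R_0$. Extend the given connection over $T\calD$; let $-\Omega'$ be its Euler form. We claim that there is a one-form $\zeta$, compactly supported in the interior of $G''$, so that $\Omega' + d\zeta$ is positive on $T\calD$. Suppose not. Then the Hahn--Banach theorem gives a positive current of mass one, tangent to $\calD$, which annihilates every such $d\zeta$ and is non-positive on $\Omega'$. In the interior this current is given by an invariant transverse measure~\cite{Sullivan}. As the fibres have infinite area, that measure is zero. So the current is supported on the boundary, where $\Omega'$ is positive. This contradiction proves the claim.

Set $\Omega_1 = \Omega' + d\zeta$. Adjusting the connection and rescaling the bundle metric makes it a curvature form. Its vector field $R_1$ is transverse to $\calD$ and extends the boundary field. Truncate $k$ near $\bdy_\pm G''$, extend it over $M_1$, and absorb $dk$ into $\eta$. Then $\eta(R_1) > 0$ on $G''$. We do this in both copies. By Remark~\ref{Rem:Flatten}, the forms $\pm x$ extend across the blocks to a rational closed form $x_1$ with $x_1(R_1) \geq 0$. Set $b = x_1 + \epsilon \eta$. For small rational $\epsilon > 0$ we have $b(R_1) > 0$ and $|\epsilon \eta(R_0)| < 1/4$.

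\emph{The four properties.} Property (1) holds by construction.

Let $Y$ be a component of the complement of the cuts. Since the near edges form a tree, $Y$ lifts to $M_\infty$. If $Y$ contains no block then $\Omega_1 = \pm\Omega_0$ is exact on it. Otherwise $Y$ contains one block, which separates it: $Y = Y_- \cup G'' \cup Y_+$. Here $\Omega_1 = \pm\Omega_0$ on $Y_\pm$, so it is exact there. We now use rational coefficients. The first homology of each boundary component of $G''$ injects into $H_1(G'')$. By the retraction, it then injects into $H_1(M_1)$. So, by Mayer--Vietoris, $H_2(Y)$ is generated by $H_2(Y_\pm)$ and $H_2(G'')$. The last of these is generated by a boundary component, which lies in $Y_+$. This proves (2). The positive cuts of $Y$ cobound $Y_+$ with a boundary component of $G''$. This proves (4).

Finally, fix a cut and a lift of it to $\HH^3$. Near the cut we have $\pm b = \omega - \xi \pm \epsilon\eta$, and $\xi$ is a weighted sum of step forms. Let $\calX'$ consist of the planes whose step forms contribute to this sum on the lifted collar. This family is scattered for the fundamental group of the cut. By the choice of $C_1$, its step forms have disjoint supports. Apply Lemma~\ref{Lem:Close} and separability inside of $\pi_1(M_1)$. We obtain a finite cover with a closed form $\xi'$, equal to $\xi$ near a lift of the cut, so that $|\xi'(R_0)| \leq 1/4$ everywhere. Taking $b' = \omega - \xi' \pm \epsilon\eta$ proves (3).
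\end{proof}

\section{Tiles}
\label{Sec:Tiles}

\subsection{Configurations}

Choose a finite regular cover $M_2$ of $M$ which covers $M_1$ and all of the covers in Proposition~\ref{Prop:Reversal}(3). We also require $M_2$ to cover a cover retracting to $\pi_1(N)$, and a cover of $M_1$ retracting to $\pi_1(Y_0)$.

\begin{definition}
A \emph{configuration} consists of a curvature form, a closed one-form, and a set of cuts on $M_2$, of one of the following kinds.
\begin{itemize}
\item The \emph{mixed} configurations are $\pm(\Omega_1, b)$, with the cuts lifted from $M_1$.
\item The \emph{pure} configurations are $\pm(\Omega_0, (1 - s)\omega + s b')$. Here $s \in [0,1]$, and $b'$ is one of the forms in Proposition~\ref{Prop:Reversal}(3). Every edge is a cut.
\end{itemize}
The \emph{pieces} of a configuration are the components obtained by cutting along the cuts.
\end{definition}

In every configuration the one-form is positive on the vector field, with a uniform lower bound. Each cut is \emph{outgoing} for one piece and \emph{incoming} for one piece, according to the co-orientation of $U$. After enlarging $M_2$, using mod two homology covers of the dual graphs, we may assume that these two pieces are distinct.

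Fix a rational primitive $\beta_0$ of $\Omega_0$ on the collar of $U$. On each piece $Y$ fix a rational primitive $\beta_Y$ of the curvature form. We make these choices independent of $s$, and so that negating the configuration negates $\beta_Y$. Near a boundary component $k$ of $Y$, with sign $\pm$, the form $\beta_Y \mp \beta_0$ is closed. We call its class the \emph{offset} $\tau_{Y,k}$.

We identify every edge of $M_2$ with a fixed regular cover $\widehat{U}$ of $U$. Set $V = H^1(\widehat{U}; \RR)$. Give $V$ a rational inner product, invariant under deck transformations. The offsets are rational vectors in $V$. Let $\Lambda$ be a rational multiple of $H^1(\widehat{U}; \ZZ)$, to be fixed below. Let $\Delta$ consist of a basis of $\Lambda$ together with its pairwise sums.

\subsection{Independent classes}

The next lemma is the reason that we need $U$ to be malnormal.

\begin{lemma}
\label{Lem:Filling}
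Suppose that $j$ is an edge of a finite cover of $M_2$. Suppose that $\delta \in V$ is rational and non-zero. Then some further finite cover has a rational cohomology class with the following properties. It restricts to a multiple $f_k \delta$ on each edge $k$ over $j$, with some $f_k \neq 0$. It restricts to zero on all other edges.
\end{lemma}

\begin{proof}
The groups $P_i$ of the edges form a malnormal collection of quasi-convex subgroups. Wise's malnormal special quotient theorem, in the form of~\cite[Corollary~2.8]{AGM}, provides finite index normal subgroups $\dot{P}_i \lhd P_i$ with the following property. Suppose that $N_i \lhd P_i$ lies in $\dot{P}_i$, and that $P_i/N_i$ is hyperbolic and virtually special. Then the Dehn filling along the $N_i$ is hyperbolic and virtually special, and contains the groups $P_i/N_i$.

Take $N_j = \dot{P}_j \cap \ker \delta$. For $i \neq j$ take $N_i = \dot{P}_i$. The image of $P_j$ is virtually infinite cyclic, and the other images are finite. An infinite cyclic subgroup of the image of $P_j$ is a virtual retract of the filling. The pullback of the retraction is the desired class.
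\end{proof}

We call this class a \emph{variation} at $j$, in the direction $\delta$.

Suppose that $M_3$ is a finite cover of $M_2$. Let $E \subset H^1(M_3; \RR)$ consist of those classes $v$ whose restriction to each edge $k$ is pulled back from a vector $v_k \in V$. We call $v_k$ the \emph{value} of $v$ at $k$, and we identify classes having the same values. Let $E_\Lambda \subset E$ be the lattice of classes with all values in $\Lambda$.

\begin{lemma}
\label{Lem:Rich}
We may choose $M_3$, regular over $M$, to have the following property. Suppose that $j$ is an edge of $M_2$. Suppose that $z \in V$ has $\|z\| \leq 1$. Then there is a non-empty set $T$ of edges of $M_3$ over $j$ as follows.
\begin{enumerate}
\item Every vector of $\Lambda$ is the common value on $T$ of some class in $E_\Lambda$.
\item Some class in $E$ has value $z$ on $T$, and has values of norm less than one elsewhere.
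\item At each edge not in $T$, the classes in $E$ which vanish on $T$ take all values in $V$.
\item For each $\delta \in \Delta$, some class in $E_\Lambda$ vanishes off of $T$ and has values $f_k \delta$ on $T$. Here the $f_k$ are integers with greatest common divisor one.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$ and $z$. We pass to covers repeatedly. At each stage we keep a \emph{current edge}, which lies over the previous one. We begin with $j$.

Let $\delta$ be a basis vector of $\Lambda$. Take a variation at the current edge in the direction $\delta$, scaled so that the $f_k$ are integers with no common factor. Move to an edge $k$ with $f_k \neq 0$. For each prime $p$ dividing $f_k$, repeat this, moving to an edge where the new coefficient is prime to $p$. An integer combination of these classes has value $\delta$ on the current edge. We do this for every basis vector. Now (1) holds for any set of edges over the current edge.

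We next note that a variation can be chosen to have all $f_k \in (-1, 1]$, with the value one attained. First scale it so that $\max |f_k| = f_{k_0} = 1$. Then add a small multiple of a variation at $k_0$ which has a positive coefficient. Finally rescale.

If $z = 0$ then (2) is immediate, taking $T$ to be the current edge. Otherwise write $z = \sum_{i=1}^n t_i \delta_i$, where the $\delta_i$ are rational and orthogonal, and $t_n \neq 0$. For $i = 1, \ldots, n$ in turn, take a variation $v^i$ at the current edge, in the direction $\delta_i$, normalised as above. Move to an edge where its coefficient is one. Let $T$ be the set of all edges where the coefficient of $v^n$ is one. Then $\sum t_i v^i$ has value $z$ on $T$. At any other edge, no coordinate is larger in absolute value than that of $z$, and the last is strictly smaller. This gives (2).

By (1), the same cover and the same $T$ serve for all vectors near $z$. So finitely many covers serve for all $j$ and $z$. In each of these, take variations at every edge in every direction from $\Delta$. Let $M_3$ be a regular cover of $M$ on which all of these are defined. Replace each $T$ by its preimage. The variations at edges outside of $T$, and their deck translates, give (3). Those at an edge of $T$ give (4).
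\end{proof}

We fix $M_3$ and the finitely many sets $T$. Choose an integer $q$ so that, in (3), every vector of $q\Lambda$ is the value of a class in $E_\Lambda$ vanishing on $T$. None of this is affected by rescaling $\Lambda$. We now fix $\Lambda$ so that all offsets lie in $q\Lambda$.

From now on we identify a piece with its full preimage in $M_3$.

\subsection{States and tiles}

Fix a small $\rho > 0$; we will say how small in Lemma~\ref{Lem:Glue}. Let $\calB \subset V$ be the closed ball of radius $\rho$.

A \emph{label} $i$ is a configuration together with one of its cuts in $M_2$. It has a sign. It also gives a closed one-form $\theta_i$ on the collar of $\widehat{U}$. Two labels $i$ and $i'$ are \emph{close}, via a deck transformation $\gamma$ of $\widehat{U}$, if they have the same sign and both $\theta_i - \gamma^* \theta_{i'}$ and its class have norm less than $\rho$.

We keep only finitely many rational values of $s$, including zero and one. We space them so that consecutive values give close labels. So there are now finitely many configurations and labels. By Proposition~\ref{Prop:Reversal}(3), every label is joined, by a chain of close labels, to one with $\theta_i = \pm\omega$.

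Let $K$ be a large integer so that every $K[\theta_i]$ lies in $\Lambda$.

\begin{definition}
A \emph{state} is a pair $(i, z)$, where $i$ is a label and $z \in \Lambda \cap K\calB$. States $(i, z)$ and $(i', z')$ are \emph{neighbours} if $i$ and $i'$ are close via some $\gamma$ for which
\[
K[\theta_i] + z = \gamma^* \left( K[\theta_{i'}] + z' \right).
\]
In particular, every state neighbours itself.
\end{definition}

\begin{definition}
A \emph{tile} is a piece $Y$ together with a state for each of its boundary components $k$. We require that there is a class $v \in E_\Lambda$ so that, for each $k$, the pair $(i_k, v_k + \tau_{Y,k})$ is a state and neighbours the chosen one. Here $i_k$ is the label of $k$. A non-empty finite list of tiles, with repetitions allowed, is \emph{balanced} if every state appears equally often on incoming and outgoing boundary components.
\end{definition}

For each $K$ there are only finitely many tiles.

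\begin{lemma}
\label{Lem:Glue}
Suppose that $\rho$ is sufficiently small, and then that $K$ is sufficiently large. Suppose that there is a balanced list of tiles. Then some finite cover of $M$ satisfies the hypotheses of Proposition~\ref{Prop:Criterion}.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $\rho$, $s$, or $K$. Consider a tile. Let $b_Y$ be the one-form of its configuration. By finite-dimensionality, there is a closed form $\zeta$ on $Y$, of size $O(\rho K)$, having class $v_k$ on each boundary component $k$. We equip the tile with the primitive
\[
B = \beta_Y + K b_Y + \zeta
\]
of its curvature form. Suppose that $k$ has been assigned the state $(i, z)$. Map $k$ to $\widehat{U}$ using the deck transformation in the definition of neighbours. Then on the collar of $k$, the form $B \mp \beta_0$ is closed, has class $K[\theta_i] + z$, and is within $O(\rho K + 1)$ of $K\theta_i$.

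Match each outgoing boundary component with an incoming one having the same state. All boundary components are copies of one regular cover of $U$. So we may glue matched components by isomorphisms over $\widehat{U}$. The result is a finite cover of $M$; let $P$ be one of its components. Matched components have the same sign, so the curvature forms glue. The torsion of the result is bounded independently of $P$.

On each collar the two primitives differ by an exact form of size $O(\rho K + 1)$. This is the differential of a function of the same size. Using a cutoff function, we obtain a global primitive $B$ with
\[
B(R) \geq cK - O(\rho K + 1).
\]
Here $c > 0$ is the uniform lower bound for the configurations. The lemma follows.
\end{proof}

\subsection{Solving the gluing equations}

Suppose that $F$ is a real function on states. For a piece $Y$ and a class $v \in E_\Lambda$ we set
\[
D_Y F(v) = \sum_{k \text{ outgoing}} F(i_k, v_k + \tau_{Y,k}) \; - \sum_{k \text{ incoming}} F(i_k, v_k + \tau_{Y,k}).
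\]
Let $\calA$ be the vector space of those functions $F$ so that
\begin{itemize}
\item $F(i, \cdot)$ is affine for every label $i$,
\item $F$ takes equal values on neighbours, and
\item for every piece $Y$, the quantity $D_Y F = D_Y F(v)$ does not depend on $v$.
\end{itemize}

In a single configuration, pairing with the one-form of that configuration would detect the Euler class. The next lemma says that this obstruction has disappeared.

\begin{lemma}
\label{Lem:Cancel}
Suppose that $K$ is large and that $F$ lies in $\calA$. Then $\sum_Y D_Y F = 0$, where the sum is over all pieces of all configurations.
\end{lemma}

\begin{proof}
If $i$ and $i'$ are close via $\gamma$, then the linear parts of $F(i, \cdot)$ and $F(i', \cdot)$ correspond under $\gamma^*$. The form $\omega$ is invariant under deck transformations. So all positive labels have a common, deck invariant, linear part $a_+ \in V^*$. Likewise the negative labels have a common linear part $a_-$. We claim that $a_+ = a_-$. By invariance it suffices to check this on $H^1(U)$.

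Suppose that $\delta$ lies in $H^1(M_\infty) \cong H^1(U)$. By the choice of $M_2$, the pullback of any class on $N$ to a piece of a pure configuration extends over $M_2$. It thus gives an element of $E$. Since $D_Y F$ is constant, $a_\pm$ takes the same value on the restrictions of $\delta$ to all edges of $M_\infty$. Call this value $a_\pm(\delta)$.

Similarly, some piece $Y$ of a mixed configuration covers $Y_0$ and has the property that the pullback of $\delta$ extends over $M_2$. Let $m$ be the number of its positive outgoing boundary components, minus the number of its positive incoming ones. By Proposition~\ref{Prop:Reversal}(4) we have $m \neq 0$. Since $\bdy Y$ is null-homologous in $M_\infty$, the same count for negative components is $-m$. So $m \cdot a_+(\delta) - m \cdot a_-(\delta) = 0$, proving the claim.

Set $a = a_+ = a_-$. Evaluate at $v = 0$ and sum over the pieces of one configuration. The constant terms of $F$ cancel. What remains is $a$ applied to a signed sum of offsets. The negative configuration has the negatives of these offsets. So the two contributions cancel.
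\end{proof}

\begin{proposition}
\label{Prop:Balanced}
For all sufficiently large $K$ there is a balanced list of tiles.
\end{proposition}

\begin{proof}
Suppose that this fails for a sequence $K \to \infty$. The gluing equations have integer coefficients. So, by Gordan's theorem of the alternative, for each such $K$ there is a function on states with the following property. On every tile, its sum over the outgoing states is strictly greater than its sum over the incoming states.

Write this function as $A_K + F_K$, where $A_K \in \calA$ is chosen to minimise $\sup |F_K|$. Set $\kappa_{Y,K} = D_Y A_K$. Thus
\begin{equation}
\label{Eqn:Strict}
D_Y F_K(v) + \kappa_{Y,K} > 0
\end{equation}
whenever the left-hand side is defined. We rescale so that
\begin{equation}
\label{Eqn:Normal}
\sup |F_K| + \max_Y |\kappa_{Y,K}| = 1.
\end{equation}
We pass to a subsequence so that $\kappa_{Y,K}$ converges, to $\kappa_Y$ say. By Lemma~\ref{Lem:Cancel} we have $\sum_Y \kappa_Y = 0$. For each label $i$ and residue $r \in \Lambda/q\Lambda$, we restrict $F_K(i, \cdot)$ to the residue class and shrink its domain by the factor $K$. This gives a step function on $\calB$. We may assume that these converge weakly.

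\begin{claim}
\label{Clm:Uniform}
They converge uniformly, to continuous functions $\Phi_i(\cdot, r)$. Also, the sum of the $\kappa_Y$ over any one configuration is zero.
\end{claim}

\begin{proof}
Fix $i$ and $r$, and a point $z \in \calB$. Suppose that $z_K \in \Lambda \cap K\calB$ is any sequence, with residue $r$, so that $z_K/K \to z$. Apply Lemma~\ref{Lem:Rich} to the cut of $i$ and the vector $z/\rho$. This gives a set $T$, and a class $v \in E$ whose value on $T$ is $z$ and whose other values lie in the interior of $\calB$. By Lemma~\ref{Lem:Rich}(1) there are classes $v^K \in E_\Lambda$, all congruent modulo $qE_\Lambda$, so that $v^K$ has value $z_K$ on $T$ and $v^K/K \to v$.

Suppose that $Y$ is a piece of the configuration of $i$. If $T$ lies in $\bdy Y$ then, when working with $Y$, we subtract a fixed element of $qE_\Lambda$ from $v^K$ to cancel the offset on $T$. Now apply~\eqref{Eqn:Strict} to $v^K + w$. Average over all $w \in E_\Lambda$ which vanish on $T$ and have norm at most $\epsilon K$. Here $\epsilon$ is fixed, and so small that all values off of $T$ stay well inside $K\calB$.

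Suppose that $k$ is not in $T$. By Lemma~\ref{Lem:Rich}(3) and the choice of $q$, on each residue class the rescaled values at $k$ equidistribute with respect to an integrable density. So, by weak convergence, the average of the term for $k$ converges. The offsets lie in $q\Lambda$, so the limit is the same for the pieces on the two sides of $k$.

Let $\lambda_Y$ be $\kappa_Y$ plus the signed sum of these limits. Set $\sigma = \sum \lambda_Y = \sum \kappa_Y$, summing over the configuration. Let $Y'$ and $Y''$ be the pieces for which $T$ is outgoing and incoming, respectively. We have
\[
|T| \liminf F_K(i, z_K) + \lambda_{Y'} \geq 0, \qquad
-|T| \limsup F_K(i, z_K) + \lambda_{Y''} \geq 0.
\]
For all other pieces we have $\lambda_Y \geq 0$. Adding these gives
\[
\sigma \geq |T| \left( \limsup F_K(i, z_K) - \liminf F_K(i, z_K) \right) \geq 0.
\]
The numbers $\sigma$, over all configurations, sum to zero. So they all vanish. Thus $F_K(i, z_K)$ converges for every choice of the sequence $z_K$. Interleaving sequences shows that the limit depends only on $i$, $z$, and $r$. As $\calB$ is compact, the claim follows.
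\end{proof}

Fix a configuration. Suppose that $v \in E$ has all values in the interior of $\calB$. Suppose that $w$ lies in $E_\Lambda$. Approximate $Kv$ by classes congruent to $w$ modulo $qE_\Lambda$. Taking the limit in~\eqref{Eqn:Strict} gives
\begin{equation}
\label{Eqn:Limit}
\sum_{k \text{ outgoing}} \Phi_{i_k}(v_k, w_k) \; - \sum_{k \text{ incoming}} \Phi_{i_k}(v_k, w_k) + \kappa_Y \geq 0
\end{equation}
for each piece $Y$. By Claim~\ref{Clm:Uniform} the left-hand sides sum to zero. So equality holds in~\eqref{Eqn:Limit}.

Fix a label $i$, a residue $r$, and a point $z$ in the interior of $\calB$. By parts (1) and (2) of Lemma~\ref{Lem:Rich}, we may choose $v$ and $w$ to have values $z$ and $r$ on $T$. We add to them multiples of the class given by part (4). The equality in~\eqref{Eqn:Limit} then gives
\begin{equation}
\label{Eqn:Mean}
\sum_{k \in T} \Phi_i(z + t f_k \delta, \, r + m f_k \delta) = |T| \cdot \Phi_i(z, r)
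\end{equation}
for all $\delta \in \Delta$, all small real $t$, and all integers $m$. The same $T$ and $f_k$ serve for all points near $z$.

Take $t = 0$ in~\eqref{Eqn:Mean}. The $f_k$ have no common factor. So, by the maximum principle, $\Phi_i(z, \cdot)$ is invariant under translation by $\delta$. Thus $\Phi_i$ does not depend on $r$. Now differentiate~\eqref{Eqn:Mean} twice in $t$, treating both sides as distributions in $z$. We find that
\[
\Big( \sum_{k \in T} f_k^2 \Big) \, \partial_\delta^2 \Phi_i = 0
\]
for every $\delta \in \Delta$. So the Hessian of $\Phi_i$ vanishes, and $\Phi_i$ is affine.

Suppose that $i'$ is close to $i$. Suppose that $z'$ lies in the interior of $\calB$, and that $(i, Kz)$ and $(i', Kz')$ satisfy the equation defining neighbours. In the tiles used above we may replace every state on $T$ by its neighbour with label $i'$. This does not change the contribution of $A_K$. In the limit, the piece for which $T$ is outgoing gives $\Phi_{i'}(z') \geq \Phi_i(z)$. The piece for which $T$ is incoming gives the opposite inequality.

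We deduce that the function $(i, z) \mapsto \Phi_i(z/K)$ lies in $\calA$. By Claim~\ref{Clm:Uniform} it differs from $F_K$ by $o(1)$. Since $A_K$ was chosen to minimise $\sup |F_K|$, we have $\sup |F_K| \to 0$. So every $\Phi_i$ vanishes. The equality in~\eqref{Eqn:Limit} then implies that every $\kappa_Y$ vanishes. This contradicts~\eqref{Eqn:Normal}.
\end{proof}

\subsection{Anosov covers}

\begin{theorem}
\label{Thm:Main}
Every closed hyperbolic three-manifold has a finite cover carrying a contact Anosov flow.
\end{theorem}

\begin{proof}
Pass to an oriented finite cover $M$ as in Corollary~\ref{Cor:Setup}. Choose $\rho$ as in Lemma~\ref{Lem:Glue}. For large $K$, Proposition~\ref{Prop:Balanced} gives a balanced list of tiles. The theorem now follows from Lemma~\ref{Lem:Glue} and Proposition~\ref{Prop:Criterion}.
\end{proof}

\begin{corollary}
\label{Cor:Loom}
Every closed hyperbolic three-manifold has a finite cover containing a link whose complement has a veering triangulation with the following property. Its loom space is the universal cover of the strip $\{|x - y| < 1\}$, foliated horizontally and vertically, minus a discrete set.
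\end{corollary}

\begin{proof}
The flow given by Theorem~\ref{Thm:Main} is transitive. So it has a Birkhoff section~\cite{Fried83}. We drill out the boundary of the section. What remains is the suspension of a pseudo-Anosov map with no interior singularities. Its lifted orbit space is a loom space, and the induced triangulation descends to a veering triangulation of the link complement~\cite{Agol11, SS}. By Proposition~\ref{Prop:Criterion}, the orbit space before drilling is the diagonal strip.
\end{proof}

\end{document}
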